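\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\jcal}{\mathcal{J}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\renewcommand{\phi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Universal large deviations for sup norms]
{Random polynomials of high degree and universal large deviations for sup norms}
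\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $s_N$ be a random $\lcal^2$-normalized holomorphic section of the $N$-th power of a positive line bundle $L$ over a compact K\"ahler manifold $M$ of dimension $m$. We prove that for every $t>0$,
$$\frac{\log\Prob\{\|s_N\|_\infty\le t\}}{\dim H^0(M,L^N)}\ \longrightarrow\ -I_m(t),$$
where the function $I_m$ depends only on $m$. It diverges logarithmically at a threshold $\tau_m>1$, and the smallest sup norm of a normalized section tends to $\tau_m$ on every $M$. The asymptotics remain valid when $t$ grows with $N$, and they contain the $\sqrt{\log N}$ estimate of Shiffman and Zelditch with its optimal constant. We also find the large deviation rates for both tails of the $\lcal^p$ norms. All of the results hold for almost-holomorphic sections on symplectic manifolds.
\end{abstract}

\maketitle
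\tableofcontents

\section{Introduction}

Concentration of measure on a sphere of large dimension bounds the probability that a norm is far from its median, but it seldom gives the true size of that probability. The simplest example is the space of complex functions on $d$ points of mass $1/d$. A random element of its $\lcal^2$ unit sphere has sup norm close to $\sqrt{\log d}$. The probability that the sup norm is at most a fixed $t>1$ is exponentially small in $d$, while Levy's inequality gives only a negative power of $d$. In this example the exact rate can be found because the values of the function are essentially independent.

This paper treats the same problem for polynomials and holomorphic sections, whose values are tied together by analyticity. We work with the three \emph{complex ensembles} $\hcal_N$ of Shiffman and Zelditch \cite{SZ1}:
\begin{enumerate}
\item[i)] polynomials of degree at most $N$ in $m$ complex variables, regarded as sections over $M=\CP^m$ with the Fubini--Study metric;
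\item[ii)] the spaces $H^0(M,L^N)$, where $L$ is a positive Hermitian line bundle over a compact K\"ahler manifold $(M,\omega)$ and $\omega=\frac i2\Theta_L$;
\item[iii)] their almost-holomorphic analogues $H^0_J(M,L^N)$ on a compact symplectic manifold $(M,\omega)$ with a compatible almost complex structure.
\end{enumerate}
In each case $M$ is connected and has real dimension $2m$, and $d_N=\dim\hcal_N\sim c_1(L)^mN^m/m!$. The norms $\|\cdot\|_p$ refer to the \emph{probability} measure $V$ proportional to $\omega^m$. We write $\nu_N$ for the Haar probability measure on the $\lcal^2$ unit sphere $S\hcal_N$.

The main theorem of \cite{SZ1} says that
\begin{equation}\label{SZbound}
\nu_N\big\{\|s\|_\infty>C\sqrt{\log N}\big\}=O(N^{-2})
\end{equation}
for some constant $C$. In the holomorphic case, Feng and Zelditch \cite{FZ} showed that the median of $\|s\|_\infty$ is asymptotic to $\sqrt{m\log N}$. They deduced that a deviation of size $\ep\sqrt{\log N}$ has probability $O(N^{-c\ep^2})$.

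Our main result describes the distribution of the sup norm from above the median all the way down to its least possible value. The answer is expressed through the Gaussian field
$$f(u)=e^{-|u|^2/2}\sum_{\alpha}c_\alpha\frac{u^\alpha}{\sqrt{\alpha!}}\qquad(u\in\C^m),$$
where the $c_\alpha$ are independent standard complex Gaussians. Let $\la$ be $\pi^{-m}$ times Lebesgue measure, let $Q_R=[-R/2,R/2]^{2m}\subset\C^m$, and put
\begin{equation}\label{Idef}
I_m(t)=-\lim_{R\to\infty}\frac1{\la(Q_R)}\log\Prob\Big\{\sup_{Q_R}|f|\le t,\ \int_{Q_R}|f|^2\,d\la\ge\la(Q_R)\Big\}.
\end{equation}

\begin{theo}\label{main}
The limit \eqref{Idef} exists, and for each of the complex ensembles,
\begin{equation}\label{LDsup}
\lim_{N\to\infty}\frac1{d_N}\log\nu_N\{\|s\|_\infty\le t\}=-I_m(t)\qquad\text{for every }t>0.
\end{equation}
Furthermore:
\begin{enumerate}
\item[a)] The function $I_m:(0,\infty)\to(0,\infty]$ is continuous and nonincreasing. There is a number $\tau_m\in(1,\infty)$ such that $I_m(t)<\infty$ exactly when $t>\tau_m$.
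\item[b)] At the two ends of this range,
$$I_m(t)\asymp\log\frac1{t-\tau_m}\quad(t\downarrow\tau_m),\qquad I_m(t)\sim t^{2m}e^{-t^2}\quad(t\to\infty).$$
\item[c)] For each $\ep>0$, uniformly for $\tau_m+\ep\le t\le N^{1/10}$,
$$\nu_N\{\|s\|_\infty\le t\}=\exp\big(-(1+o(1))\,d_N\,I_m(t)\big).$$
\end{enumerate}
\end{theo}

Thus the geometry enters only through the number $d_N$. Taking $t=C\sqrt{\log N}$ in (b) and (c), and applying the Borel--Cantelli lemmas, we obtain the sharp form of \eqref{SZbound}:

\begin{cor}\label{sharp}
If $C>\sqrt m$, then
$$\nu_N\big\{\|s\|_\infty>C\sqrt{\log N}\big\}\sim\frac{c_1(L)^m}{m!}\,(C^2\log N)^m\,N^{m-C^2}.$$
Hence \eqref{SZbound} holds if and only if $C>\sqrt{m+2}$. For independent $s_N\in S\hcal_N$, the lower and upper limits of $\|s_N\|_\infty/\sqrt{\log N}$ are almost surely $\sqrt m$ and $\sqrt{m+1}$.
\end{cor}

Large values of $t$ belong to classical extreme value theory, and there we use the method of Pickands \cite{Pi}. The substance of Theorem \ref{main} lies at bounded $t$, where the constraint is felt throughout $M$.

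The limit \eqref{LDsup} leaves open whether there are exceptional sections below the threshold. Our second result shows that there are none.

\begin{theo}\label{minimum}
For each of the complex ensembles,
$$\lim_{N\to\infty}\ \min_{s\in S\hcal_N}\|s\|_\infty=\tau_m.$$
\end{theo}

Bounds of order $\sqrt{\log N}$ for random polynomials go back to Salem and Zygmund \cite{SaZ}. Deviations of the maximum by exponentially large factors were estimated by Shiffman, Zelditch and Zrebiec \cite{SZZ}. Normalized sections with bounded sup norms were constructed by Ryll and Wojtaszczyk \cite{RW}, Bourgain \cite{Bo} and Shiffman \cite{Sh}, and full orthonormal bases of such sections have recently been obtained in all dimensions \cite{GFR,WZZ,UB}. These constructions bound the minimum in Theorem \ref{minimum}, a quantity that is mentioned among the open problems of \cite{SZ1}. The new points here are that this minimum converges to a universal constant, and that the measure of the bounded sections has an exact and universal exponential rate.

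Our last result concerns the $\lcal^p$ norms. Theorem 1.3 of \cite{SZ1} bounds their upper tails by $\exp(-cr^2N^{2m/p})$ at distance $r$ above an unspecified constant. We find the exact rate in both tails. Put $\Gamma_p=\Gamma(1+p/2)$.

\begin{theo}\label{Lp}
Let $2<p<\infty$. There are a number $\tau_{m,p}<\Gamma_p^{1/p}$ and a continuous function $I_{m,p}:(\tau_{m,p},\Gamma_p^{1/p})\to(0,\infty)$, depending only on $m$ and $p$, such that for each of the complex ensembles, $\min_{S\hcal_N}\|s\|_p\to\tau_{m,p}$ and
\begin{align}
d_N^{-1}\log\nu_N\{\|s\|_p\le t\}&\to-I_{m,p}(t)&&(\tau_{m,p}<t<\Gamma_p^{1/p}),\label{lowerp}\\
d_N^{-2/p}\log\nu_N\{\|s\|_p>t\}&\to-\big[(p/2)^m(t^p-\Gamma_p)\big]^{2/p}&&(t>\Gamma_p^{1/p}).\label{upperp}
\end{align}
\end{theo}

The analogue of \eqref{upperp} for $\ell^p$ norms is in Kabluchko, Prochno and Th\"ale \cite{KPT}. On a flat torus with $m=1$, the minimization of $\|s\|_4$ is Abrikosov's problem; see \cite{AS} and, for its recent solution, \cite{DS,AR}.

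For a stationary Gaussian process, the existence of an exponential rate for staying in a strip follows from correlation inequalities and subadditivity (see \cite{FFM}). That argument needs a convex event, and our event $\{\|s\|_\infty\le t\|s\|_2\}$ is not convex. We proceed instead in two steps. First we prove a universal large deviation principle for the distribution of the values of a section. This is done by approximation with independent blocks, in the spirit of Donsker and Varadhan \cite{DV}. The value distribution does not detect sparse peaks, so it gives only the upper bound in \eqref{LDsup}. The second step is to show that such peaks can be removed, without leaving $\hcal_N$, at an arbitrarily small exponential cost in measure.

Several questions remain. We have no closed formula for $I_m$ or $\tau_m$. For $m=1$ the theta function of the hexagonal lattice is a natural candidate for the extremal, but we do not prove that it is one. For large $m$ we show only that $\tau_m\ge\sqrt{m/e}$. The real ensembles of \cite{SZ1} are not treated here.

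\section{Notation and background}

Throughout, $N$ is large. The letters $C,c$ denote positive constants that may depend on the ensemble and on $p$, but not on $N$. Any further dependence is displayed.

\subsection{Bergman--Szeg\"o kernels}

We regard sections of $L^N$ as functions on the unit circle bundle $X\subset L^*$ that satisfy $s(e^{i\theta}x)=e^{iN\theta}s(x)$. Functions and measures on $M$ are identified with invariant ones on $X$. Let $\Pi_N$ be the orthogonal projection onto $\hcal_N$ and let $\{S_j\}$ be an orthonormal basis of $\hcal_N$. We put
$$K_N(x,y)=\frac1{d_N}\sum_jS_j(x)\overline{S_j(y)},\qquad\la_N=d_NV,\qquad\rho=\sqrt N\,\dist_M,$$
so that $\Pi_Na(x)=\int K_N(x,y)a(y)\,d\la_N(y)$. Distances and balls in $M$ always refer to $\rho$. A ball of radius $r$ has $\la_N$-measure at most $Cr^{2m}$, and at least $cr^{2m}$ if $r\le\sqrt N$.

Fix a smoothly bounded family of Heisenberg coordinate systems in the sense of \cite{SZ2}, one for each center in $X$ and each unitary frame at the point below it. By a \emph{chart} we mean a map $\phi$ that sends $u\in\C^m$, $|u|<c\sqrt N$, to the point of $X$ with coordinates $(u/\sqrt N,0)$ in one of these systems. For $|u|=o(\sqrt N)$, a chart identifies $\rho$ with the Euclidean distance and $\la_N$ with $\la$, up to factors $1+o(1)$.

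The covariance of the field $f$ is
$$K(u,v)=e^{u\cdot\bar v-|u|^2/2-|v|^2/2}.$$
It is also the kernel of the orthogonal projection $P$ of $\lcal^2(\la)$ onto the functions $F$ for which $e^{|u|^2/2}F$ is entire. We use only the following properties of the ensembles; see \cite[\S2.2]{SZ1} and \cite[Theorem 3.1 and \S5]{SZ2}.
\begin{enumerate}
\item[(K1)] $K_N(x,x)=1+O(1/N)$ uniformly on $X$.
\item[(K2)] $K_N(\phi(u),\phi(v))=K(u,v)+O(N^{-1/2})$ in $\ccal^k$ on bounded sets, for every $k$, uniformly in the chart $\phi$.
\item[(K3)] $|K_N(x,y)|\le C(k)\,(1+\rho(x,y))^{-k}$ for every $k$.
\end{enumerate}

We record three consequences. Put $w=(1+\rho)^{2m+1}$. By (K3) there is a constant $C_0$ such that
\begin{equation}\label{schur}
\int|K_N(x,y)|\,w(x,y)\,d\la_N(y)\le C_0\qquad(x\in X).
\end{equation}
By Schur's test, $\Pi_N$ therefore has norm at most $C_0$ on every $\lcal^q$.

The other two follow by using (K2) on a large ball and (K3) outside it. For each $\theta>0$ there is an $r\in(0,1)$ such that, for large $N$ and all charts,
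\begin{equation}\label{equi}
\int|K_N(\phi(u),y)-K_N(\phi(0),y)|\,d\la_N(y)\le\theta\qquad(|u|\le r).
\end{equation}
Finally, if $a_N$ are uniformly bounded measurable sections of $L^N$ and $\phi_N$ are charts, then
\begin{equation}\label{loclim}
\begin{gathered}
a_N\circ\phi_N\to a\ \text{ weakly on bounded sets}\\
\Longrightarrow\quad(\Pi_Na_N)\circ\phi_N\to Pa\ \text{ locally uniformly}.
\end{gathered}
\end{equation}
In particular, if the $s_N\in\hcal_N$ are uniformly bounded, then a subsequence of $s_N\circ\phi_N$ converges locally uniformly to a function $F$ with $F=PF$.

An \emph{$\ell$-cube} is the projection to $M$ of $\phi(Q_\ell)$ for some chart $\phi$.

\begin{lem}\label{cubes}
Let $0<\ell=\ell_N=o(\sqrt N)$. There are a family of disjoint $\ell$-cubes and a family of $\ell$-cubes covering $M$, each of which has $(1+o(1))\,d_N/\la(Q_\ell)$ members.
\end{lem}

\begin{proof}
Given $\ep>0$, cut $M$ into finitely many pieces whose boundaries have measure zero. We may assume that each piece lies in a coordinate patch in which the metric and the almost complex structure are within $\ep$ of the standard ones. At each point of the patch choose a unitary frame within $O(\ep)$ of the coordinate frame. For large $N$, the corresponding $\ell$-cube lies between the concentric coordinate cubes of sides $(1\pm C\ep)\ell/\sqrt N$.

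For the first family, use the centers of those cells of a grid of mesh $(1+2C\ep)\ell/\sqrt N$ that lie inside the piece. For the second, use those cells of a grid of mesh $(1-2C\ep)\ell/\sqrt N$ that meet the piece. Then let $\ep\to0$ slowly as $N\to\infty$.
\end{proof}

\begin{lem}\label{net}
{\rm a)} There are points $x_1,\dots,x_n\in X$, with $n\le Cd_N$, such that all $s\in\hcal_N$ satisfy
$$\|s\|_\infty\le2\max_i|s(x_i)|,\qquad\sum_i|s(x_i)|\le Cd_N\|s\|_1.$$

{\rm b)} For each $\eta>0$ there is a $\de>0$ such that, for large $N$, the set $\{s\in\hcal_N:\|s\|_1\le\de\}$ can be covered by at most $e^{\eta d_N}$ sup norm balls in $\hcal_N$ of radius $\eta$.
\end{lem}

\begin{proof}
Take $\theta=1/2$ in \eqref{equi} and let the $x_i$ lie over a maximal $r/2$-separated set. The reproducing formula gives $\|s\|_\infty\le\max|s(x_i)|+\frac12\|s\|_\infty$. It also gives the second inequality, since $\sum_i|K_N(x_i,y)|\le C$ by (K3).

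For (b), label $s$ by the vector in $\Z^{2n}$ obtained by rounding toward zero the real and imaginary parts of the numbers $6s(x_i)/\eta$. By (a), two sections with the same label differ by at most $\eta$ in sup norm, and the labels have $\ell^1$ norm at most $Cd_N\de/\eta$. Hence, for any $a>0$, the number of labels is at most
$$e^{aCd_N\de/\eta}\Big(\sum_{k\in\Z}e^{-a|k|}\Big)^{2n}.$$
Choose $a$ large and then $\de$ small.
\end{proof}

\subsection{Gaussian sections}

Let $g=d_N^{-1/2}\sum c_jS_j$, where the $c_j$ are independent standard complex Gaussians. The covariance of $g$ is $K_N$, and its law $\ga_N$ has density proportional to $e^{-d_N\|s\|_2^2}$. The direction $g/\|g\|_2$ has law $\nu_N$ and is independent of $\|g\|_2$. Since $d_N\|g\|_2^2$ has a Gamma distribution, for $\de>0$ we have
\begin{equation}\label{radial}
\Prob\big\{\big|\|g\|_2-1\big|>\de\big\}\le2e^{-d_N\de^2},\qquad\Prob\{1\le\|g\|_2\le1+\de\}\to\tfrac12.
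\end{equation}

We shall use three standard inequalities for centered Gaussian vectors.
\begin{itemize}
\item \emph{Concentration} \cite{Le}. If $U$ is a real $\ell$-Lipschitz function of independent standard complex Gaussians, then $\Prob\{U-\E U>r\}\le e^{-r^2/\ell^2}$ for $r>0$.
\item \emph{Correlation} \cite{Ro}. The probability of a finite intersection of closed symmetric convex sets is at least the product of their probabilities.
\item \emph{Anderson's inequality} \cite{An}. The probability of a symmetric convex set does not increase when the covariance is increased in the sense of quadratic forms.
\end{itemize}

The correlation inequality and Lemma \ref{net}(a) give $\ga_N\{\|s\|_\infty\le1\}\ge c^{2d_N}$. For a symmetric set $B$ and $0<\ep\le1$, the form of the density shows that $\ga_N(\ep B)\ge\ep^{2d_N}\ga_N(B)$ and $\ga_N(h+B)\ge e^{-d_N\|h\|_2^2}\ga_N(B)$. Therefore
\begin{equation}\label{ball}
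\ga_N\{\|s-h\|_\infty\le\ep\}\ge e^{-d_N\|h\|_2^2}(c\ep)^{2d_N}\qquad(h\in\hcal_N,\ 0<\ep\le1).
\end{equation}

\section{Value distributions}\label{s-values}

Let $\pcal$ be the compact space of probability measures on $[0,\infty]$. Its weak topology is given by the metric
$$D(\mu,\mu')=\sum_{k\ge1}\frac1{k2^k}\Big|\int e^{-kx}\,d(\mu-\mu')(x)\Big|.$$
The \emph{value distribution} $\mu_s\in\pcal$ of a section $s$ is the image of $V$ under $|s|$. Note that $D(\mu_s,\mu_{s'})\le\|s-s'\|_1$. We write $|\mu|_p$ for the $\lcal^p(\mu)$ norm of the function $x$, so that $|\mu_s|_p=\|s\|_p$. Each $|\cdot|_p$ is lower semicontinuous. If $p>2$, then $|\cdot|_2$ is continuous on the sets $\{|\mu|_p\le t\}$, by uniform integrability.

\subsection{A large deviation principle}

\begin{theo}\label{LDP}
There is a convex lower semicontinuous function $\jcal:\pcal\to[0,\infty]$, depending only on $m$, such that for closed $F\subset\pcal$ and open $G\subset\pcal$,
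\begin{align*}
\limsup_{N\to\infty}d_N^{-1}\log\Prob\{\mu_g\in F\}&\le-\inf_F\jcal,\\
\liminf_{N\to\infty}d_N^{-1}\log\Prob\{\mu_g\in G\}&\ge-\inf_G\jcal.
\end{align*}
\end{theo}

Let $\mu^R$ be the image under $|f|$ of normalized Lebesgue measure on $Q_R$. It is a random element of $\pcal$. Let $\mu^{R,n}$ be the average of $n$ independent copies of it.

\begin{lem}\label{couple}
Let $\de,A>0$, and let $R$ be sufficiently large. Let $n\sim d_N/\la(Q_R)$ be the number of disjoint $R$-cubes in Lemma \ref{cubes}. Then for large $N$, one can realize $g$ and $\mu^{R,n}$ on the same probability space so that
$$\Prob\{D(\mu_g,\mu^{R,n})\ge\de\}\le e^{-Ad_N}.$$
\end{lem}

\begin{proof}
Let $W$ be complex white noise on the space of sections of $L^N$ that are square integrable for $\la_N$. We may take $g(x)=\int K_N(x,y)\,dW(y)$. Call the cubes $B_j$ and their charts $\phi_j$.

The restrictions of $W$ to the $B_j$ are independent. Pulling back by $\phi_j$ and multiplying by the square root of the Jacobian, which is $1+o(1)$, turns them into white noises on $(Q_R,\la)$. Extend these independently to white noises $W_j$ on $(\C^m,\la)$. Then the fields $f_j(u)=\int K(u,v)\,dW_j(v)$ are independent copies of $f$, and we use them to define $\mu^{R,n}$.

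Put $Q'=Q_{R-2\sqrt R}$, and consider the Gaussian vector $\Delta=(g\circ\phi_j-f_j)_j$ in $\bigoplus_j\lcal^2(Q',\la)$. Its components are
\begin{align*}
\Delta_j(u)={}&\int_{M\setminus B_j}K_N(\phi_j(u),y)\,dW(y)-\int_{\C^m\setminus Q_R}K(u,v)\,dW_j(v)\\
&+\int_{Q_R}k_j(u,v)\,dW_j(v),
\end{align*}
where $k_j=o(1)$ uniformly, by (K2). In the first two terms the kernels are restricted to pairs of points at distance at least $\sqrt R/2$. By (K3) and Schur's test, the corresponding operators into $\bigoplus_j\lcal^2(Q',\la)$ have norm at most $C/R$ and Hilbert--Schmidt norm at most $C\sqrt{d_N}/R$. The third operator is block diagonal, and it satisfies the same bounds for large $N$.

Thus $\|\Delta\|$ is a $C/R$-Lipschitz function of the noise, and its mean is at most $C\sqrt{d_N}/R$. For large $R$, concentration gives
$$\Prob\big\{\|\Delta\|>\tfrac\de4\sqrt{d_N}\big\}\le e^{-c\de^2R^2d_N}.$$
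The sets $\phi_j(Q')$ account for all but a fraction $O(R^{-1/2})+o(1)$ of the volume of $M$. The test functions $e^{-kx}/k$ are bounded by $1$ and are $1$-Lipschitz. Hence
$$D(\mu_g,\mu^{R,n})\le CR^{-1/2}+o(1)+2\|\Delta\|/\sqrt{d_N},$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LDP}]
By Cram\'er's theorem in locally convex spaces \cite[Theorem 6.1.3]{DZ}, the averages $\mu^{R,n}$ satisfy a large deviation principle on $\pcal$ as $n\to\infty$, with speed $n\la(Q_R)$ and a convex rate function $\jcal_R$. Let $B(\mu,\de)$ denote an open $D$-ball, and define
$$a_R(\mu,\de)=\inf_{B(\mu,\de)}\jcal_R,\qquad\jcal(\mu)=\sup_{\de>0}\,\limsup_{R\to\infty}\,a_R(\mu,\de).$$
The function $\jcal$ is lower semicontinuous and depends only on $m$. Since $D$ comes from a norm, each $a_R(\cdot,\de)$ is convex, and hence so is $\jcal$.

Fix $\mu$, and let $L^+(\de)$ and $L^-(\de)$ be the upper and lower limits of $d_N^{-1}\log\Prob\{\mu_g\in B(\mu,\de)\}$. By Lemma \ref{couple}, for all large $R$,
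$$L^+(\de)\le\max\{-A,-a_R(\mu,3\de)\},\qquad-a_R(\mu,\de)\le\max\{-A,L^-(2\de)\}.$$
Let $R\to\infty$, then $A\to\infty$, and then $\de\to0$. We find that $L^+(\de)$ and $L^-(\de)$ both tend to $-\jcal(\mu)$. This gives the bound for open sets at once. The bound for closed sets follows by covering them with finitely many balls.
\end{proof}

\subsection{Removing peaks}

The sets $\{|\mu|_p\le t\}$ have empty interior in $\pcal$, so Theorem \ref{LDP} gives no lower bound for their probabilities. The next lemma overcomes this difficulty. It is essential that the factor in its conclusion is $1+\de$ rather than $C_0$.

\begin{lem}\label{trunc}
Given $\de,A>0$, there is an $\ep>0$ such that the following holds for large $N$. Suppose that $T\ge1$, $s\in\hcal_N$, $\|s\|_2\le A$ and $\|(|s|-T)_+\|_1\le\ep$. Then there is an $s'\in\hcal_N$ with
$$\|s-s'\|_1\le\de,\qquad\|s'\|_q\le(1+\de)\,\|\min(|s|,T)\|_q\quad(1\le q\le\infty).$$
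\end{lem}

\begin{proof}
Let $h=(|s|-T)_+$. For a small $\eta\in(0,1)$, define
$$\chi(x)=\min_y\frac{(1+\eta\rho(x,y))^{2m+1}}{1+h(y)/T},\qquad s'=\Pi_N(\chi s).$$
Taking $y=x$ shows that $0<\chi\le1$ and $\chi|s|\le\min(|s|,T)$. By the triangle inequality and convexity,
$$\chi(x)/\chi(y)\le(1+\eta\rho(x,y))^{2m+1}\le1+\eta\,w(x,y).$$
By symmetry, $|\chi(x)-\chi(y)|\le\eta\,w(x,y)\min\{\chi(x),\chi(y)\}$. Now
$$(s'-\chi s)(x)=\int K_N(x,y)\,(\chi(y)-\chi(x))\,s(y)\,d\la_N(y),$$
so \eqref{schur} and Schur's test yield
\begin{equation}\label{comm}
\|s'-\chi s\|_q\le C_0\eta\,\|\chi s\|_q.
\end{equation}
This proves the bound on $\|s'\|_q$ if $C_0\eta\le\de$.

It remains to show that $\chi$ is close to $1$ on most of $M$. Put
$$\tilde h(x)=\int h(y)\,w(x,y)^{-1}\,d\la_N(y).$$
Then $\|\tilde h\|_1\le C\ep$ and $\tilde h(y)\le w(x,y)\tilde h(x)$. Let $\theta=\eta^{2m+2}/2$, let $r$ be as in \eqref{equi}, and let $\phi$ be a chart centered at $y$. From the reproducing formula, the bound $|s|\le T+h$ and (K3), we get
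$$|s(y)|\le T+h(\phi(u))+\theta T+C\tilde h(y)\qquad(|u|\le r).$$
Averaging over $u$ gives $h(y)\le\theta T+C(\eta)\tilde h(y)$.

Suppose that $\chi(x)<1/(1+\eta)$. Then for some $y$,
$$h(y)>\eta T(1+\eta\rho(x,y))^{2m+1}\ge2\theta T\,w(x,y).$$
Comparing the two bounds on $h(y)$, we find that $\tilde h(x)\ge\theta/C(\eta)$. By Markov's inequality, these points $x$ form a set of $V$-measure at most $C'(\eta)\ep$. Together with \eqref{comm}, this gives
$$\|s-s'\|_1\le A\|1-\chi\|_2+C_0\eta A\le A\big(\eta+\sqrt{C'(\eta)\ep}+C_0\eta\big).$$
We choose first $\eta$ and then $\ep$ to make the right side at most $\de$.
\end{proof}

\begin{lem}\label{lower}
Let $2<p\le\infty$. Suppose that $\jcal(\mu)<\infty$, $1\le|\mu|_2<\infty$ and $|\mu|_p<t|\mu|_2$. Then
$$\liminf_{N\to\infty}d_N^{-1}\log\nu_N\{\|s\|_p\le t\}\ge-\jcal(\mu).$$
\end{lem}

\begin{proof}
Fix $A\ge|\mu|_2$ with $(A-1)^2\ge\jcal(\mu)+2$. Let $\eta\in(0,1)$ be small. Take $\de\le\eta$ from Lemma \ref{net}(b), and then $\ep$ from Lemma \ref{trunc}. If $p=\infty$, let $T=|\mu|_\infty$. Otherwise choose $T\ge1$ with $\int(x-T)_+\,d\mu<\ep$. Consider
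$$E=\{s\in\hcal_N:\ \|s\|_2\le A,\ D(\mu_s,\mu)<\de'\}.$$
The integral of $(x-T)_+$ is continuous on $\{|\cdot|_2\le A\}$. We can therefore fix $\de'\le\eta$ so that all $s\in E$ satisfy
$$\|(|s|-T)_+\|_1\le\ep,\qquad\|\min(|s|,T)\|_p\le|\mu|_p+\eta.$$
By Theorem \ref{LDP} and \eqref{radial}, $\ga_N(E)\ge e^{-(\jcal(\mu)+\eta)d_N}$ for large $N$.

Let the $h_i$ be the centers of the balls in Lemma \ref{net}(b). Given $s\in E$, take $s'$ from Lemma \ref{trunc} and choose $i$ with $\|s-s'-h_i\|_\infty\le\eta$. The section $s''=s-h_i$ satisfies $D(\mu_{s''},\mu)\le3\eta$ and
$$\|s''\|_p\le(1+\eta)(|\mu|_p+\eta)+\eta,\qquad\|s''\|_2\le(1+\eta)\|s\|_2+\eta.$$
Since $|\cdot|_2$ is lower semicontinuous, it follows that $\|s''\|_p\le t\|s''\|_2$ if $\eta$ is small enough. Thus $E$ is covered by the sets
$$E_i=\big\{s:\ \|s-h_i\|_p\le t\|s-h_i\|_2,\ \ \|s-h_i\|_2^2\le\|s\|_2^2+C(A)\eta\big\}.$$
Comparing the Gaussian densities at $s$ and at $s-h_i$, we obtain
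$$\ga_N(E_i)\le e^{C(A)\eta d_N}\ga_N\{\|s\|_p\le t\|s\|_2\}=e^{C(A)\eta d_N}\nu_N\{\|s\|_p\le t\}.$$
There are at most $e^{\eta d_N}$ indices $i$. Sum over them and let $\eta\to0$.
\end{proof}

\subsection{Norms at a fixed level}

For $2<p\le\infty$ and $t>0$, the set
$$\fcal_p(t)=\{\mu\in\pcal:\ |\mu|_p\le t,\ |\mu|_2\ge1\}$$
is compact and convex. We define
$$I_{m,p}(t)=\inf_{\fcal_p(t)}\jcal,\qquad\tau_{m,p}=\inf\{t:\ I_{m,p}(t)<\infty\}.$$
The function $I_{m,p}$ is nonincreasing. By compactness and lower semicontinuity, it is right continuous.

\begin{prop}\label{fixed}
Let $2<p\le\infty$. Then $\min_{S\hcal_N}\|s\|_p\to\tau_{m,p}<\infty$. For every $t>0$,
\begin{equation}\label{upper}
\limsup_{N\to\infty}d_N^{-1}\log\nu_N\{\|s\|_p\le t\}\le-I_{m,p}(t).
\end{equation}
For $t>\tau_{m,p}$, the limit exists and equals $-I_{m,p}(t)$, and $I_{m,p}$ is continuous at $t$.
\end{prop}

\begin{proof}
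We drop the indices $m,p$. For $\ep>0$,
$$\nu_N\{\|s\|_p\le t\}\ \Prob\{1\le\|g\|_2\le1+\ep\}\le\Prob\{\mu_g\in\fcal((1+\ep)t)\}.$$
Hence \eqref{upper} follows from Theorem \ref{LDP}, \eqref{radial} and right continuity.

Let $\sigma_N=\min_{S\hcal_N}\|s\|_p$, and let $h_N$ attain this minimum. We first check that $\sigma_N$ is bounded. By concentration, $\|g\|_1\ge1/2$ and $\|g\|_2\le2$ with probability tending to $1$. Also $\E\|(|g|-T)_+\|_1\to0$ as $T\to\infty$, uniformly in $N$. So for some fixed $T$, Lemma \ref{trunc} with $\de=1/4$ and $A=2$ applies to a realization of $g$. It produces a section with $\|s'\|_\infty\le2T$ and $\|s'\|_2\ge1/4$, and thus $\sigma_N\le8T$.

Let $t>\liminf\sigma_N$. Choose $\ep\in(0,1)$ so that $(1+2\ep)\sigma_N+\ep\le t$ for infinitely many $N$. For these $N$, consider the sup norm ball of radius $\ep$ about $(1+2\ep)h_N$. Its Gaussian measure is at least $e^{-C(\ep)d_N}$, by \eqref{ball}. The value distributions of its elements lie in the compact set $\{|\mu|_p\le t,\ |\mu|_2\ge1+\ep\}$. By Theorem \ref{LDP}, there is therefore a $\mu_0$ with
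\begin{equation}\label{mu0}
|\mu_0|_p\le t,\qquad|\mu_0|_2>1,\qquad\jcal(\mu_0)<\infty.
\end{equation}
This shows that $\tau\le\liminf\sigma_N$. Conversely, if $I(t)<\infty$ and $t'>t$, then Lemma \ref{lower} shows that $\nu_N\{\|s\|_p\le t'\}>0$ for all large $N$. Hence $\limsup\sigma_N\le\tau$.

Now let $t>\tau$. Let $\mu$ minimize $\jcal$ on $\fcal(t)$, take $\mu_0$ as in \eqref{mu0}, and put $\mu^{(\theta)}=(1-\theta)\mu+\theta\mu_0$ for $0<\theta<1$. Then $|\mu^{(\theta)}|_p\le t$ and $|\mu^{(\theta)}|_2>1$, so Lemma \ref{lower} applies to $\mu^{(\theta)}$ at some level $t'<t$. By \eqref{upper} and the convexity of $\jcal$,
$$-I(t')\ge\liminf_{N\to\infty}d_N^{-1}\log\nu_N\{\|s\|_p\le t'\}\ge-(1-\theta)I(t)-\theta\jcal(\mu_0).$$
Letting $\theta\to0$ gives both the lower bound at level $t$ and the left continuity of $I$ at $t$.
\end{proof}

\section{$\lcal^\infty$ norms: Proof of Theorems \ref{main} and \ref{minimum}}

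In this section we write $I=I_{m,\infty}$ and $\tau=\tau_{m,\infty}$. As above, $h_N\in S\hcal_N$ has the least sup norm $\sigma_N$, so that $\sigma_N\to\tau$. We first study $I$ near $\tau$. Next we identify $I$ with the limit \eqref{Idef}, and finally we let $t$ grow with $N$.

\subsection{The threshold}

\begin{lem}\label{gap}
We have $\tau>1$.
\end{lem}

\begin{proof}
Otherwise $\sigma_N\to1$, and $\int(\sigma_N-|h_N|)^2\,dV\le\sigma_N^2-1\to0$. By Lemma \ref{cubes} there are then charts $\phi_N$ with $|h_N\circ\phi_N|\to1$ in $\lcal^2(Q_1)$. By \eqref{loclim} we obtain a limit $F$ such that $e^{|u|^2/2}F$ is entire and $|F|=1$ on $Q_1$. This would make $|u|^2$ pluriharmonic on $Q_1$, which is false.
\end{proof}

\begin{prop}\label{threshold}
For small $\ep>0$,
$$c\log(1/\ep)-C\le I(\tau+\ep)\le2\log(1/\ep)+C.$$
\end{prop}

\begin{proof}
For large $N$, every $s$ with $\|s-h_N\|_\infty\le c\ep$ satisfies $\|s\|_\infty\le(\tau+\ep)\|s\|_2$. The upper bound thus follows from \eqref{ball} and Proposition \ref{fixed}.

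For the lower bound, put $t=\tau+\ep$ and $E=\{s:\|s\|_\infty\le t,\ \|s\|_2\ge1\}$. By \eqref{radial}, $\nu_N\{\|s\|_\infty\le\tau+\ep/2\}\le3\ga_N(E)$ for large $N$. It therefore suffices to prove that
\begin{equation}\label{Esmall}
\ga_N(E)\le C^{d_N}\ep^{cd_N}\qquad\text{for large }N.
\end{equation}
We show that each $s\in E$ comes within $O(\ep)$ of the level $t$ at many separated points, and that each of these points costs a factor $O(\ep)$.

\smallskip\noindent{\it Step 1.} Let $s\in E$, and let $B$ be a large constant. Put $\kappa=C_0tB\ep$ and
$$Z=\{|s|\ge t-\kappa\},\quad G=\{x:\rho(x,Z)>B\},\quad s'=s+B\ep\,\Pi_N(1_Gs).$$
By \eqref{schur}, $|s'|\le t$ outside $Z$, and $|s'|\le t(1+C_0\ep)$ on $Z$. On the other hand,
$$\|s'\|_2\ge\frac{\langle s',s\rangle}{\|s\|_2}\ge1+\frac{B\ep}t\int_G|s|^2\,dV.$$
For large $N$ we have $\sigma_N\ge\tau-\ep$, and so
$$(\tau-\ep)\Big(1+\frac{B\ep}t\int_G|s|^2\,dV\Big)\le(\tau+\ep)(1+C_0\ep).$$
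Hence $\int_G|s|^2\,dV\le C/B$. Fix $B$, independently of $\ep$, so that this is at most $1/2$. Then $V(M\setminus G)\ge1/(2t^2)$.

By (K3) there is a constant $b>2$ with the following property: if the $y_j$ are $b$-separated and $\rho(x,y_i)\le1$, then
\begin{equation}\label{domin}
\sum_{j\ne i}|K_N(x,y_j)|\le\tfrac14.
\end{equation}
The balls of radius $B+b+2$ about a maximal $(b+2)$-separated subset of $Z$ cover $M\setminus G$. That subset therefore has at least $n:=\lceil cd_N\rceil$ points.

\smallskip\noindent{\it Step 2.} Say that $x\in X$ is \emph{near} $y\in X$ if $\rho(x,y)\le1$ and $\Re K_N(x,y)\ge3/4$. By (K2) and equivariance, there is a set $Y\subset X$ of at most $Cd_N$ points such that every $x\in X$ is near some point of $Y$. Indeed, take a fine net in $M$ and a bounded number of points in the fiber over each of its points.

For a $b$-separated set $\{y_1,\dots,y_n\}\subset Y$, let $E'$ be the set of sections $s$ with $\|s\|_\infty\le t$ such that, for each $j$, we have $\Re s(x_j)\ge t-\kappa$ at some point $x_j$ near $y_j$. Every fiber of $X$ contains a point where $s=|s|$. So by Step 1, the sets $E'$ cover $E$. There are at most $2^{|Y|}$ of them.

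Fix one such set, and put $k_j=K_N(\cdot,y_j)$. Suppose that $s,\tilde s\in E'$ and that $\tilde s-s=\sum a_jk_j$ with real $a_j$. Interchanging $s$ and $\tilde s$ if necessary, we have $a_i=\max|a_j|$ for some $i$. At the point $x_i$ that belongs to $s$, \eqref{domin} gives
$$\kappa\ge\Re(\tilde s-s)(x_i)\ge\tfrac34a_i-\tfrac14a_i.$$
Thus $|a_j|\le2\kappa$ for all $j$.

Write $g=\sum a_jk_j+g^\perp$, where the $a_j$ are real and $g^\perp$ is orthogonal to the $k_j$ for the real inner product. The matrix $d_N\Re\langle k_j,k_i\rangle=\Re K_N(y_i,y_j)$ has its eigenvalues in $[1/2,2]$, by (K1) and \eqref{domin}. The vector $(a_j)$ is independent of $g^\perp$, and its density is at most $(2/\pi)^{n/2}\le1$. Conditioning on $g^\perp$, we get $\ga_N(E')\le(4\kappa)^n$. Since $\kappa\le C\ep$, this proves \eqref{Esmall}.
\end{proof}

It follows that $I(\tau)=\infty$ and that $I:(0,\infty)\to[0,\infty]$ is continuous. By Proposition \ref{fixed}, the left side of \eqref{LDsup} now equals $-I(t)$ for every $t>0$.

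\subsection{Identification of the rate function}

The probability in \eqref{Idef} is $p_R=\Prob\{\mu^R\in\fcal\}$, where $\fcal=\fcal_\infty(t)$.

\begin{prop}\label{identify}
For every $t>0$, we have $\la(Q_R)^{-1}\log p_R\to-I(t)$.
\end{prop}

\begin{proof}
Since $\fcal$ is convex, Lemma \ref{couple} gives, for large $R$,
$$p_R^{\,n}\le\Prob\{\mu^{R,n}\in\fcal\}\le\Prob\{D(\mu_g,\fcal)\le\de\}+e^{-Ad_N}.$$
Apply Theorem \ref{LDP}, and then let $R\to\infty$, $A\to\infty$ and $\de\to0$. This shows that the upper limit of $\la(Q_R)^{-1}\log p_R$ is at most $-I(t)$.

For the lower limit we may assume that $t>\tau$. Because $I$ depends only on $m$, we are free to choose the ensemble. Take the flat torus $M=\C^m/\sqrt\pi\,\Z[i]^m$, for which $d_N=N^m$. In the variable $u=\sqrt Nz$, a fundamental domain is $Q_\ell$ with $\ell=\sqrt{\pi N}$, and $\la_N=\la$. Sections of $L^N$ become functions on $\C^m$ that satisfy $s(v+a)=e_a(v)s(v)$ for $a\in\ell\,\Z[i]^m$, where $|e_a|=1$ and $e_0=1$. The projection $\Pi_N$ is the operator $P$ acting on such functions. This gives the usual theta series
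$$K_N(u,v)=\sum_ae_a(v)K(u,v+a).$$

Given $R$, take the least $N$ with $\ell\ge R+2\sqrt R$, so that $d_N\sim\la(Q_R)$. With a single white noise $W$ on $\C^m$, put $f=\int K(\cdot,v)\,dW(v)$ and $g=\int_{Q_\ell}K_N(\cdot,v)\,dW(v)$. On $Q_{R+2}$ the variance of $f-g$ is $O(e^{-cR})$. Since $e^{|u|^2/2}(f-g)$ is entire, the sub-mean value inequality gives $\sup_{Q_R}|f-g|\le C\|f-g\|_{\lcal^2(Q_{R+2})}$. By concentration, for fixed $\ep>0$ and large $R$,
$$\Prob\Big\{\sup_{Q_R}|f-g|>\ep\Big\}\le\exp(-e^{cR}).$$

Suppose that $\|g\|_\infty\le t-\ep$ and $\|g\|_2\ge1+2\ep$. Then the quadratic mean of $g$ over $Q_R$ is at least $1+\ep$ for large $R$. If also $|f-g|\le\ep$ on $Q_R$, then $\mu^R\in\fcal$. Hence
$$p_R\ge\nu_N\Big\{\|s\|_\infty\le\frac{t-\ep}{1+3\ep}\Big\}\,\Prob\{1+2\ep\le\|g\|_2\le1+3\ep\}-\exp(-e^{cR}).$$
The second factor is at least $e^{-C\ep d_N}$ for small $\ep$ and large $N$. Let $R\to\infty$ and then $\ep\to0$, and use the continuity of $I$.
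\end{proof}

Thus $I=I_m$ and $\tau=\tau_m$. This proves \eqref{LDsup} and Theorem \ref{minimum}. It also proves Theorem \ref{main}(a), except for the positivity of $I_m$, which is obtained below.

\begin{rem}
The flat torus also shows that $\tau_m^2\ge m/e$. Write $s=e^{-|u|^2/2}F$ with $F$ entire, and put $|\nabla s|^2=e^{-|u|^2}\sum|\partial_jF-\bar u_jF|^2$. Then $\sum\partial_j\bar\partial_j|s|^2=|\nabla s|^2-m|s|^2$, so the mean of $|\nabla s|^2$ is $m\|s\|_2^2$. Cauchy's estimate on the unit ball gives $|\nabla s|^2\le e\|s\|_\infty^2$ at the origin. By Heisenberg translation the same bound holds everywhere.
\end{rem}

\subsection{High levels}

Put $\Lambda(t)=d_N\,t^{2m}e^{-t^2}$.

\begin{prop}\label{high}
Suppose that $t=t_N\to\infty$ and $t=O(N^{1/10})$, along some sequence of integers $N\to\infty$. Then
$$-\log\nu_N\{\|s\|_\infty\le t\}\sim\Lambda(t).$$
\end{prop}

We first prove the same statement for $g$. Note that $\Lambda(t+O(t^{-2}))\sim\Lambda(t)$. By (K1), we may therefore replace $g$ by $g/\sqrt{K_N(x,x)}$ in that part of the proof. The new covariance, which we still call $K_N$, satisfies (K2) and (K3) and equals $1$ on the diagonal.

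\begin{lem}\label{local}
Let $S\subset\C^m$ be compact and nonempty. Uniformly in the chart $\phi$,
$$e^{t^2}\,\Prob\Big\{\max_{u\in S}|g(\phi(u/t))|>t\Big\}\to H(S):=\int_{\C^m}e^{-\dist(\xi,S)^2}\,d\la(\xi).$$
\end{lem}

\begin{proof}
Write $g(\phi(u))=k(u)\zeta+r(u)$, where $\zeta=g(\phi(0))$ and $k(u)=K_N(\phi(u),\phi(0))$. The field $r$ is independent of $\zeta$ and vanishes at $0$. By (K2), the Sobolev inequality and concentration, its $\ccal^2$ norm $\|r\|$ on the unit ball has Gaussian tails, uniformly in $N$ and $\phi$. Also by (K2), its differential at $0$ converges in law to $u\mapsto u\cdot\bar\xi$, where $\xi$ is a standard Gaussian vector in $\C^m$. Finally, $k(u/t)=1-|u|^2/(2t^2)+o(t^{-2})$ on $S$.

Write $|\zeta|^2=t^2+y$, so that $y$ has density $e^{-t^2-y}$ on $(-t^2,\infty)$. By phase invariance we may take $\zeta>0$. For fixed $y$, we obtain
$$|g(\phi(u/t))|^2-t^2\ \longrightarrow\ y+2\Re(u\cdot\bar\xi)-|u|^2=y+|\xi|^2-|u-\xi|^2$$
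in law, uniformly on $S$. If $y<0$, then $|g(\phi(u/t))|\le t+(y/2+C(S)\|r\|)/t$. The conditional probability of exceeding $t$ is then at most $C(S)e^{-c(S)y^2}$. By dominated convergence, the limit in the lemma is
$$\int e^{-y}\,\Prob\{y+|\xi|^2>\dist(\xi,S)^2\}\,dy=\E\,e^{|\xi|^2-\dist(\xi,S)^2}=H(S).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
Fix a large $R$, and cover $M$ by $(R/t)$-cubes as in Lemma \ref{cubes}. The correlation inequality and Lemma \ref{local} give
$$-\log\Prob\{\|g\|_\infty\le t\}\le(1+o(1))\,\frac{H(Q_R)}{\la(Q_R)}\,\Lambda(t).$$
Here $H(Q_R)/\la(Q_R)=(1+\sqrt\pi/R)^{2m}$, which tends to $1$ as $R\to\infty$.

For the opposite bound, let $S=Q_R\cap R^{-1}\Z^{2m}$. Then $|S|\le CR^{4m}$, and $H(S)/\la(Q_R)\to1$ as $R\to\infty$. Take disjoint small cubes of side $(R+2\sqrt R)/t$ from Lemma \ref{cubes}, with charts $\phi_j$. Put
$$S^{(j)}=\phi_j(S/t),\qquad A_j=\Big\{\max_{S^{(j)}}|g|>t\Big\}.$$
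The sets $S^{(j)}$ are at mutual distance at least $\sqrt R/t$.

Take also disjoint $t^2$-cubes from Lemma \ref{cubes}, and call the concentric cubes of side $t^2-2t$ \emph{blocks}. The blocks are at mutual distance at least $t$. We keep only the indices $j$ whose small cube lies in a block; this discards a fraction $o(1)$ of them. For a block $B$, let $A_B$ be the union of the events $A_j$ that belong to it.

We estimate $\Prob(A_B)$ by inclusion and exclusion. Let $k=|K_N(x,y)|$, and write $g(y)=K_N(y,x)g(x)+\sqrt{1-k^2}\,\zeta$, where $\zeta$ is a standard Gaussian independent of $g(x)$. If $|g(y)|\ge|g(x)|>t$, then $|\zeta|^2\ge t^2(1-k)/2$. By (K2) and (K3), $1-k\ge c\min(\rho,1)^2$ when $\rho=\rho(x,y)\ge1/t$. For such pairs,
$$\Prob\{|g(x)|>t,\ |g(y)|>t\}\le2e^{-t^2}e^{-c\min(t\rho,\,t)^2}.$$
At most $C(1+a)^{2m}$ of the sets $S^{(i)}$ lie within distance $a/t$ of $S^{(j)}$, and a block contains at most $Ct^{6m}$ of them. Summing over the other indices $i$ in the block of $j$, we get
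$$\sum_i\Prob(A_i\cap A_j)\le C|S|^2e^{-t^2}\big(e^{-cR}+t^{6m}e^{-ct^2}\big).$$
Lemma \ref{local} now gives
\begin{equation}\label{bonf}
\sum_B\Prob(A_B)\ge(1-\ep_R-o(1))\,\Lambda(t),
\end{equation}
where $\ep_R\to0$ as $R\to\infty$.

Next we decouple the blocks. Let $\Sigma$ be the covariance matrix of the values of $g$ at the $n\le C(R)d_Nt^{2m}$ points of $\bigcup S^{(j)}$. Let $\Sigma_0$ be its block diagonal part. A unit ball contains at most $C(R)t^{2m}$ of the points, so (K3) and Schur's test give $\|\Sigma-\Sigma_0\|\le t^{-7}$ for large $N$.

Add to each of the $n$ values an independent complex Gaussian of variance $t^{-7}$. The resulting covariance dominates $\Sigma_0$, and each added term exceeds $t^{-2}$ in modulus with probability $e^{-t^3}$. By Anderson's inequality,
$$\Prob\{\|g\|_\infty\le t-t^{-2}\}\,(1-e^{-t^3})^n\le\prod_B(1-\Prob(A_B)).$$
Since $ne^{-t^3}=o(\Lambda(t))$, we may apply \eqref{bonf} and let $R\to\infty$. The shift by $t^{-2}$ is immaterial, so we have proved that
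$$-\log\Prob\{\|g\|_\infty\le t\}\sim\Lambda(t).$$

Finally we return to the original field $g$ and pass to the sphere. Let $q=2\exp(-d_Nt^{-6})$. By \eqref{radial} with $\de=t^{-3}$,
$$\Prob\{\|g\|_\infty\le t-t^{-2}\}-q\le\nu_N\{\|s\|_\infty\le t\}\le\frac{\Prob\{\|g\|_\infty\le t+t^{-2}\}}{1-q}.$$
We have $\Lambda+t^2=o(d_Nt^{-6})$, where $\Lambda=\Lambda(t)$. Hence $q=o(\min(\Lambda,1)e^{-2\Lambda})$, and the proposition follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $t_k\to\infty$. By \eqref{LDsup} we can choose $N_k\ge t_k^{10}$ so large that $-d_{N_k}^{-1}\log\nu_{N_k}\{\|s\|_\infty\le t_k\}$ differs from $I_m(t_k)$ by $o(t_k^{2m}e^{-t_k^2})$. Proposition \ref{high} then shows that $I_m(t)\sim t^{2m}e^{-t^2}$. Together with Proposition \ref{threshold}, this proves (b). Since $I_m$ is nonincreasing, it is positive everywhere, which completes (a).

For (c), it suffices to consider sequences of levels that converge in $[\tau_m+\ep,\infty]$. If the limit is finite, the claim follows from \eqref{LDsup}, monotonicity in $t$, and (a). If the limit is infinite, it follows from Proposition \ref{high} and (b).
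\end{proof}

\section{$\lcal^p$ norms: Proof of Theorem \ref{Lp}}

Let $2<p<\infty$. Proposition \ref{fixed} gives the convergence of the minima, the limit \eqref{lowerp} and the continuity of $I_{m,p}$. It remains to prove \eqref{upperp}, the positivity of $I_{m,p}$ below $\Gamma_p^{1/p}$, and the inequality $\tau_{m,p}<\Gamma_p^{1/p}$.

\subsection{The sharp Lipschitz constant}

We need the asymptotic constant in \cite[Lemma 4.1]{SZ1}. Carlen's inequality \cite{Ca} states that if $e^{|u|^2/2}F$ is entire, then
\begin{equation}\label{carlen}
\int|F|^p\,d\la\le(2/p)^m\Big(\int|F|^2\,d\la\Big)^{p/2}.
\end{equation}

\begin{lem}\label{lip}
Let $b_N$ be the maximum of $\int|s|^p\,d\la_N$ over the sections $s\in\hcal_N$ with $\int|s|^2\,d\la_N=1$. Then $b_N\to(2/p)^m$.
\end{lem}

\begin{proof}
The coherent state $k=K_N(\cdot,x)/\sqrt{K_N(x,x)}$ is admissible. By (K2) and (K3), $\int|k|^p\,d\la_N\to(2/p)^m$. Thus $\liminf b_N\ge(2/p)^m$.

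Let $s_N$ be a maximizer. It satisfies the Euler--Lagrange equation $\Pi_N(|s_N|^{p-2}s_N)=b_Ns_N$. Moreover $\|s_N\|_\infty\le2$ by (K1), and $b_N\le\|s_N\|_\infty^{p-2}$. Center a chart at a maximum point of $|s_N|$, and let $b$ be any limit point of $b_N$. By \eqref{loclim}, a subsequence yields a limit $F$ with
$$F=PF\ne0,\qquad\int|F|^2\,d\la\le1,\qquad P(|F|^{p-2}F)=bF.$$
Pairing the last equation with $F$ gives $b\int|F|^2\,d\la=\int|F|^p\,d\la$. Hence $b\le(2/p)^m$ by \eqref{carlen}.
\end{proof}

\subsection{The upper tail}

By \eqref{radial}, it suffices to prove \eqref{upperp} with $g$ in place of $s$. For $T>1$, put
$$U_1=\int\min(|g|,T^2)^p\,dV,\qquad U_2=\|(|g|-T)_+\|_p.$$
Then
$$U_1\le\|g\|_p^p\le U_1+(1-1/T)^{-p}U_2^p.$$
As functions of the coefficients $c_j$, the variables $U_1$ and $U_2$ have Lipschitz constants at most $pT^{2(p-1)}d_N^{-1/2}$ and $(b_N/d_N)^{1/p}$, respectively.

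Take $T=\log N$. Then $\E U_1\to\Gamma_p$ and $\E U_2\to0$. By concentration, $\|g\|_p^p\to\Gamma_p$ in probability, and $d_N^{-2/p}\log\Prob\{U_1>\Gamma_p+\ep\}\to-\infty$ for each $\ep>0$. By concentration and Lemma \ref{lip}, for fixed $a>0$,
$$\Prob\{U_2^p>a\}\le\exp\Big(-(1+o(1))\big[(p/2)^m\,a\,d_N\big]^{2/p}\Big).$$
This proves the upper bound in \eqref{upperp}.

For the lower bound, let $k$ be the coherent state at a point $x$. Write $g=\zeta k+r$, where $\zeta$ is a standard Gaussian independent of $r$. Let $B$ be the ball of radius $\log N$ about $x$. Since $\|k\|_p\to0$ and $V(B)\to0$, we have, in probability,
$$\int_B|r|^p\,dV\to0,\qquad\int_{M\setminus B}|r|^p\,dV\to\Gamma_p.$$
Fix $a>t^p-\Gamma_p$ and put $z=[(p/2)^ma\,d_N]^{1/p}$. The event $z\le|\zeta|\le z+1$ has probability at least $\frac12e^{-z^2}$. On this event, (K2) and (K3) give
$$\int_B|\zeta k|^p\,dV\to a,\qquad\int_{M\setminus B}|\zeta k|^p\,dV\to0.$$
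Conditionally on it, $\|g\|_p^p\to\Gamma_p+a>t^p$ in probability. Letting $a\downarrow t^p-\Gamma_p$ completes the proof of \eqref{upperp}.

\subsection{The lower tail}

Let $t<t'<\Gamma_p^{1/p}$. Now fix $T$ so large that $\lim\E U_1>(t')^p$. Concentration gives $\Prob\{\|g\|_p\le t'\}\le e^{-c(t')d_N}$. By \eqref{radial}, $\nu_N\{\|s\|_p\le t\}$ is also exponentially small, and so $I_{m,p}(t)>0$.

To see that $\tau_{m,p}<\Gamma_p^{1/p}$, we take one step of gradient descent from a random section. Put $\psi(\zeta)=|\zeta|^{p-2}\zeta-\Gamma_p\zeta$ and $v=\Pi_N(\psi(g))$. Expand $\psi$ in the normalized complex Hermite polynomials. Only those of bidegrees $(j+1,j)$ occur, with coefficients $a_j$ that are not all zero. By Mehler's formula,
$$\E\,\psi(f(u))\overline{\psi(f(0))}=\sum_j|a_j|^2\,|K(u,0)|^{2j}K(u,0).$$
Since $\|v\|_2^2=\langle\Pi_N\psi(g),\psi(g)\rangle$, it follows from (K2) and (K3) that
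$$\E\|v\|_2^2\to\sum_j|a_j|^2\int|K(u,0)|^{2j+2}\,d\la(u)>0.$$

All moments of $\|v\|_p$ are bounded, by \eqref{schur}. By the Paley--Zygmund inequality, there are therefore realizations of $g$ with
$$\|v\|_2\ge c,\qquad\|v\|_p\le C,\qquad\|g\|_2\to1,\qquad\|g\|_p^p\to\Gamma_p.$$
For these, the function $\theta\mapsto\log(\|g-\theta v\|_p/\|g-\theta v\|_2)$ has derivative $-\|v\|_2^2/\Gamma_p+o(1)$ at $0$. Its second derivative is bounded near $0$, uniformly in $N$. A small fixed $\theta>0$ thus lowers the ratio by a fixed amount. Hence $\tau_{m,p}<\Gamma_p^{1/p}$, and Theorem \ref{Lp} is proved.\qed

\begin{thebibliography}{WZZ}

\bibitem[AR]{AR} \emph{The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability}, preprint, arXiv:2612.12459.

\bibitem[AS]{AS} A. Aftalion and S. Serfaty, Lowest Landau level approach in superconductivity for the Abrikosov lattice close to $H_{c_2}$, \emph{Selecta Math.} 13 (2007), 183--202.

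\bibitem[An]{An} T. W. Anderson, The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities, \emph{Proc. Amer. Math. Soc.} 6 (1955), 170--176.

\bibitem[Bo]{Bo} J. Bourgain, Applications of the spaces of homogeneous polynomials to some problems on the ball algebra, \emph{Proc. Amer. Math. Soc.} 93 (1985), 277--283.

\bibitem[Ca]{Ca} E. A. Carlen, Some integral identities and inequalities for entire functions and their application to the coherent state transform, \emph{J. Funct. Anal.} 97 (1991), 231--249.

\bibitem[DZ]{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, New York, 1998.

\bibitem[DS]{DS} G. Di Fratta and V. V. Slastikov, The triangular Abrikosov constant and the Thomas--Fermi $\Gamma$-limit of rotating Bose--Einstein condensates, arXiv:2611.17543.

\bibitem[DV]{DV} M. D. Donsker and S. R. S. Varadhan, Large deviations for stationary Gaussian processes, \emph{Comm. Math. Phys.} 97 (1985), 187--210.

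\bibitem[FFM]{FFM} N. Feldheim, O. Feldheim and S. Mukherjee, Persistence and ball exponents for Gaussian stationary processes, arXiv:2112.04820.

\bibitem[FZ]{FZ} R. Feng and S. Zelditch, Median and mean of the supremum of $L^2$ normalized random holomorphic fields, \emph{J. Funct. Anal.} 266 (2014), 5085--5107.

\bibitem[GFR]{GFR} F. Gon\c{c}alves, J. P. Ferreira and M. Radziwi\l\l, Uniformly bounded orthonormal bases of homogeneous polynomials on the complex sphere, arXiv:2610.14160.

\bibitem[KPT]{KPT} Z. Kabluchko, J. Prochno and C. Th\"ale, High-dimensional limit theorems for random vectors in $\ell_p^n$-balls, \emph{Commun. Contemp. Math.} 21 (2019), 1750092.

\bibitem[Le]{Le} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, Math. Surveys Monogr. 89, Amer. Math. Soc., Providence, 2001.

\bibitem[Pi]{Pi} J. Pickands III, Upcrossing probabilities for stationary Gaussian processes, \emph{Trans. Amer. Math. Soc.} 145 (1969), 51--73.

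\bibitem[Ro]{Ro} T. Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions, \emph{Far East J. Theor. Stat.} 48 (2014), 139--145.

\bibitem[RW]{RW} J. Ryll and P. Wojtaszczyk, On homogeneous polynomials on a complex ball, \emph{Trans. Amer. Math. Soc.} 276 (1983), 107--116.

\bibitem[SaZ]{SaZ} R. Salem and A. Zygmund, Some properties of trigonometric series whose terms have random signs, \emph{Acta Math.} 91 (1954), 245--301.

\bibitem[Sh]{Sh} B. Shiffman, Uniformly bounded orthonormal sections of positive line bundles on complex manifolds, \emph{Contemp. Math.} 644 (2015), 227--240.

\bibitem[SZ1]{SZ1} B. Shiffman and S. Zelditch, Random polynomials of high degree and Levy concentration of measure, \emph{Asian J. Math.} 7 (2003), 627--646; arXiv:math/0303335.

\bibitem[SZ2]{SZ2} B. Shiffman and S. Zelditch, Asymptotics of almost holomorphic sections of ample line bundles on symplectic manifolds, \emph{J. Reine Angew. Math.} 544 (2002), 181--222.

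\bibitem[SZZ]{SZZ} B. Shiffman, S. Zelditch and S. Zrebiec, Overcrowding and hole probabilities for random zeros on complex manifolds, \emph{Indiana Univ. Math. J.} 57 (2008), 1977--1997.

\bibitem[UB]{UB} \emph{Uniformly bounded orthonormal bases of holomorphic sections}, preprint, arXiv:2612.40884.

\bibitem[WZZ]{WZZ} P. Wang, F. Zhang and Z. Zhu, Rudin's problem on uniformly bounded homogeneous orthonormal bases, arXiv:2610.29946.

\end{thebibliography}

\end{document}
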